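# Two-phase coexistence at finite stirring rate in the sexual reproduction model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sexual reproduction model on $\mathbb Z^d$, $d\ge3$, with stirring at a large but fixed rate $\delta^{-2}/2$. We prove that the occupied and the vacant phase are both stable on an interval of birth rates, and we find the asymptotic length of this interval, which is of order $\delta^4$. On this interval the process has two distinct stationary distributions even when spontaneous births make all rates positive. Without spontaneous births, every finite population dies out although there is an equilibrium of density close to $2/3$.

## 1. Introduction

The process $\eta_t\in\{0,1\}^{\mathbb Z^d}$ evolves as follows.

- The values at neighbouring sites are exchanged at rate $\delta^{-2}/2$.
- Particles die at rate 1.
- A vacant site $x$ becomes occupied at rate $h+\beta\operatorname{avg}_{a\perp b}\eta(x+a)\eta(x+b)$. The average is over the $2d(d-1)$ pairs of orthogonal unit lattice vectors.

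For $h=0$ this is the sexual reproduction model with fast stirring of [DN, HD], also called Schlögl's second model. It is attractive. Let $\rho^\pm(\beta,h)$ be the densities of its upper and lower invariant measures. For $h=0$ put
$$\beta_e=\inf\{\beta:\rho^+(\beta,0)>0\},\qquad \beta_f=\inf\{\beta:\text{some finite population survives with positive probability}\}.$$

**Previous results.** As $\delta\to0$ the density solves a bistable reaction–diffusion equation [DFL]. Durrett and Neuhauser [DN] proved that $\beta_e\to9/2$ and conjectured that the transition is discontinuous. The equilibrium density for fixed $\beta>9/2$ was identified in [CDP]. At $\beta=9/2$, Huang and Durrett [HD] proved convergence to motion by mean curvature, and Hughes and Lin [HL] extended this past singularities; see also [FT]. Huang and Durrett, working in $d=2$, conjectured that at $\beta=9/2$ there is an equilibrium of density near $2/3$. A recent preprint [D] announces a discontinuous transition for one-dimensional relatives of the model; we do not use it.

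These results do not decide whether two phases can both be stable at a fixed stirring rate. When the two wells of the limiting equation have different depths, only one phase survives [DN, BPSV]. Coexistence is known for Toom-type models without fast stirring [T, DG, BG]. For the present model it was predicted from simulations and approximate master equations by Evans and collaborators [GLE, WLE], who traced it to the dependence of the front speed on direction. We prove that this mechanism operates.

**Result.** Let $p$ be uniform on $[-\pi,\pi]^d$. Put $\omega_i=1-\cos p_i$, $\Omega=\sum\omega_i$, $\Omega_2=\sum\omega_i^2$, and
$$q=\tfrac12E\frac{(\omega_1-\omega_2)^2}{\Omega},\qquad I=\tfrac12E\Big[(\omega_1-\omega_2)^2\Big(1+\frac{\Omega_2}{\Omega^2}+\frac{2(1-\omega_1-\omega_2)}{\Omega}\Big)\Big],\qquad \Lambda=1+\frac{I-(d-1)q}{2(1-q)}.$$

**Theorem 1.** *Let $d\ge3$. Then $\Lambda>0$, and the following hold as $\delta\to0$, for each fixed $\varepsilon>0$.*

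*(a) The two critical values differ:*
$$\beta_f-\beta_e=\Big(\frac{3\Lambda}{35d^2}+o(1)\Big)\delta^4 .$$

*(b) Uniformly in $\beta\in[\beta_e+\varepsilon\delta^4,\beta_f-\varepsilon\delta^4]$ and $h\in[0,\delta^5]$, we have $\rho^+(\beta,h)\to2/3$ and $\rho^-(\beta,h)\to0$. In particular, for every small $\delta$ the process with positive rates is non-ergodic on an open set of parameters.*

*(c) The density $\rho^+(\cdot,0)$ rises from $0$ to $2/3-o(1)$ within a window of width $o(\delta^4)$ at $\beta_e$. Also $\rho^+(\beta_f,0)\to2/3$.*

*(d) $\beta_e=9/2+(a_d+o(1))\delta^2$ with $a_d>0$. So for small $\delta$ there is no nontrivial equilibrium at $\beta=9/2$, $h=0$.*

To my knowledge, (b) is the first proof of non-ergodicity for Glauber dynamics with positive rates under arbitrarily fast stirring. By (c), the equilibrium density is already near $2/3$ at the threshold for survival. By (d), the $d\ge3$ version of the conjecture of [HD] fails at $9/2$ itself and holds after a shift of order $\delta^2$.

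Two things are not proved here. I do not show that the rise in (c) is a single jump, that is, $\rho^+(\beta_e,0)>0$. I also do not treat $d=2$.

**Method.** We show that a flat front with unit normal $n$ moves at a speed proportional to
$$\beta-\beta_\delta-\kappa\,\sigma(n)\,\delta^4+o(\delta^4),\qquad \sigma(n)=\sum_in_i^4,\quad \kappa=\frac{3\Lambda}{35d(d-1)},$$
where $\beta_\delta$ does not depend on $n$. Correlations contribute at order $\delta^2$, far above the term we need. The main work is to show that the larger terms are isotropic and to compute the first one that is not (Sections 3–7). Toom's stability theorem then gives coexistence (Section 8).

## 2. Notation and stirring estimates

Write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le\delta^{-\epsilon}Y$ for every $\epsilon>0$ and all small $\delta$. A quantity is *negligible* if it is $O(\delta^N)$ for every $N$. For random $X$, the bound is required *with overwhelming probability* (w.o.p.), meaning off an event of negligible probability. Estimates are uniform in the site, the front, the initial state, $h\le\delta^5$ and $\beta=9/2+O(\delta^2)$. Set
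$$\tau=\log^2(1/\delta),\qquad\theta=\delta^{1.4},\qquad\theta_0=\delta^{1.48}.$$

For $u\in[0,1]^{\mathbb Z^d}$ define
$$Du_x=\tfrac12\delta^{-2}\sum_{y\sim x}(u_y-u_x),\qquad \Gamma(u)=D(u^2)-2uDu,$$
$$F_x(u)=-u_x+(1-u_x)\big(h+\beta\operatorname{avg}_{a\perp b}u_{x+a}u_{x+b}\big).$$
Let $\mathcal S_t$ be the flow of $\dot u=Du+F(u)$. It preserves order.

Put $\chi(u)=u(1-u)$ and $f(u)=-u+\frac92u^2(1-u)$. The front
$$U(z)=\tfrac13\big(1+\tanh(z/\sqrt2)\big)$$
solves $\frac12U''+f(U)=0$. The functions $U-\frac13$ and $f''(U)$ are odd, and
$$J:=\int U'U''^2=\tfrac{16}{2835},\qquad\int U'^3=\tfrac8{405},\qquad\int U^2(1-U)U'=\tfrac4{81}.$$
The operator $L=\frac12\partial_z^2+f'(U)$ has simple top eigenvalue $0$, with eigenfunction $U'$. Its semigroup converges exponentially fast in sup norm to the projection on $U'$ [He, §5.4].

Fix a unit vector $n$ and an offset $\zeta$. Put $z_x=\delta n\cdot x+\zeta$, and let $y_x$ be the projection of $\delta x$ on $n^\perp$. We regard $U$ as the lattice function $U(z_x)$.

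**Locality.** The sites that can influence $\eta_t(x)$ move as random walks and branch at bounded rate. So they reach distance $R/\delta$ with probability at most $Ce^{Ct-R}$. The same bound holds for the sensitivity of $\mathcal S_t$. Hence a statement about $x$ at times $O(\tau)$ uses its hypotheses only within distance $\delta^{-2}$ of $x$. Sup norms $\|\cdot\|_\infty$ of random fields are taken over boxes of polynomial size in $1/\delta$, so union bounds cost nothing.

Let $P_s=e^{sS}$ be the semigroup of $k$ particles stirred at rate $1/2$ per edge. Let $P^0_s=e^{sS^0}$ be that of $k$ independent walks. Time $t$ for the process corresponds to $s=t/\delta^2$. Write $\bar s=1+s$. A set is *in contact* if two of its sites are neighbours.

**Lemma 2.** *Fix $k$ and let $s\le\delta^{-3}$.*

*(i) $P_s(A,B)\le C\bar s^{-kd/2}$, and each particle moves a distance $\prec\bar s^{1/2}$.*

*(ii) $\sum_B|P_s-P_s^0|(A,B)\prec\bar s^{-1}$, and $\sum_{B\ni y}|P_s-P^0_s|(A,B)\prec\bar s^{-1-d/2}$ for every $y$.*

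*(iii) Nearest-neighbour differences in $A$ of order $j\le2$ satisfy $\sum_B|\nabla^jP_s(A,B)|\prec\bar s^{-j/2}$.*

*Proof.* Each stirred particle is a simple random walk. Liggett's inequality [L, Prop. VIII.1.7] gives $P_s(A,B)\le\prod_{x\in A}P^x(X_s\in B)$. This proves (i), and shows that contact has probability $\prec\bar s^{-d/2}$.

For labelled particles,
$$P_s-P^0_s=\int_0^sP_{s-r}(S-S^0)P_r^0\,dr .$$
Here $S-S^0$ is a sum of mixed second differences in pairs of neighbouring particles. The total mass is therefore $\prec\int_0^s(1+s-r)^{-3/2}(1+r)^{-1}dr\prec\bar s^{-1}$. Fixing one endpoint gains a factor $\bar s^{-d/2}$. For $r\le s/2$ it comes from (i), and otherwise from $P^0_r$. Finally, (iii) follows from (ii) and the same bound for $P^0_s$. ∎

## 3. Concentration

Throughout, $t_0$ is a time of order $\delta^{\epsilon}$, with $\epsilon>0$ arbitrarily small. A loss $t_0^{-C}$ with $C$ independent of $\epsilon$ is thus absorbed by $\prec$.

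For a polynomial $\Phi(\eta)=\sum_A\Phi_A\prod_{x\in A}\eta(x)$ of bounded degree, put
$$\|\Phi\|=\sum_A|\Phi_A|,\qquad\|\Phi\|_*=\sup_x\sum_{A\ni x}|\Phi_A| .$$
The birth–death generator $\mathcal G$ raises the degree by at most 2 and is bounded in both norms. Stirring acts on the coefficients through $P_s$. It contracts both norms, and $\|P_s\Phi\|_*\le C\bar s^{-d/2}\|\Phi\|$.

**Lemma 3.** *If $\|\Phi\|\prec1$, then for every initial state $\eta$,*
$$E\Phi(\eta_{t_0})-\Phi(\mathcal S_{t_0}\eta)\prec\delta^2/t_0,\qquad \Phi(\eta_{t_0})-E\Phi(\eta_{t_0})\prec\|\Phi\|_*^{1/2}.$$

*Proof.* We have
$$\Phi(\eta_t)=P_{t/\delta^2}\Phi(\eta)+M_t+\int_0^t(\mathcal GP_{(t-t')/\delta^2}\Phi)(\eta_{t'})\,dt',\tag{3.1}$$
where $M_t$ is the terminal value of a martingale. Iterate this $N$ times, with $N$ so large that $t_0^N\le\delta^{10d}$.

The function $\Phi(\mathcal S_t\eta)$ has the same expansion without martingales, with $P^0$ in place of $P$ and $\sum_xF_x\partial_x$ in place of $\mathcal G$. The two reaction operators agree on monomials whose sites are more than distance 1 apart. By Lemma 2, each stirring interval of length $t'$ causes an error $\prec\delta^2/(\delta^2+t')$ in the norm $\|\cdot\|$. Integrating gives the first bound.

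Let $g_e$ be the largest change of $P_s\Phi$ under an exchange across the edge $e$. Gradient estimates for $P^0_s$ and Lemma 2(ii) give
$$\sum_eg_e\prec\|\Phi\|\bar s^{-1/2},\qquad\sup_eg_e\prec\|\Phi\|_*\bar s^{-1/2}.$$
So the martingale has jumps $O(\|\Phi\|_*)$ and bracket $\prec\|\Phi\|\,\|\Phi\|_*\int ds/\bar s\prec\|\Phi\|_*$. Burkholder's inequality bounds all its moments. The same applies to each martingale in the iteration. ∎

We also need stability of the front. For $u,u'$ within $\delta^{1/2}$ of $U$ and $t\le5\tau$,
$$\|\mathcal S_tu-U\|_\infty\prec\|u-U\|_\infty+\delta^2,\qquad\|\mathcal S_tu-\mathcal S_tu'\|_\infty\prec\|u-u'\|_\infty.\tag{3.2}$$
To see this, note that the linearized equation near $U$ preserves positivity. Since $f'(U)\le CU'$, its generator maps $\phi=U'+1/\tau$ to at most $C\phi/\tau$. Its propagators therefore have norm at most $C\tau$.

Put $m_t=E\eta_t$, $v_x=\eta_t(x)-m_t(x)$ and $V_A=E\prod_{x\in A}v_x$.

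**Lemma 4.** *(a) Suppose that $1\le t\le2$, or that $1\le t\le4\tau$ and $\|\mathcal S_1\eta-U\|_\infty\le\delta$. Then for $\|\Phi\|\prec1$ and $|A|\ge2$,*
$$\Phi(\eta_t)-\Phi(\mathcal S_t\eta)\prec\delta^{3/2}+\|\Phi\|_*^{1/2},\qquad V_A\prec\delta^2,$$
$$\mathcal S_1\eta_t-\mathcal S_{t+1}\eta\prec\delta^{3/2},\qquad m_t-\mathcal S_t\eta\prec\delta^{3/2}.$$

*(b) For every $\eta$, $\mathcal S_1\eta_\tau\le2/3+O_\prec(\delta^{3/2})$.*

*(c) If $u\ge\mathcal S_1\eta$, there is a random $\eta'\ge\eta_1$ with $\mathcal S_1\eta'-\mathcal S_1u\prec\delta^{3/2}$. The same holds with both inequalities reversed.*

*Proof.* Let $\Phi^x(\eta)$ be the truncated expansion of $E_\eta\eta_{t_0}(x)$. Each of its terms contains a stirring interval of length at least $t_0/(N+1)$. Hence $\|\Phi^x\|_*\prec\delta^3t_0^{-3/2}$. By Lemma 3, the profiles $X_j=\mathcal S_{t_0}\eta_{jt_0}$ satisfy
$$X_{j+1}-\mathcal S_{t_0}X_j\prec\delta^{3/2}/t_0 .$$
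Sum these errors, using Gronwall's inequality up to time 2 and (3.2) afterwards. This gives $X_j-\mathcal S_{(j+1)t_0}\eta\prec\delta^{3/2}t_0^{-2}$. Choose $t_0$ to divide $t$ and apply Lemma 3 on the last step to get (a). For (b), compare $X_j$ with a spatially constant supersolution instead.

For (c), fill the vacant sites of $\eta_1$ independently, with probabilities $(u-\mathcal S_1\eta)/(1-\mathcal S_1\eta)$. By the bounded differences inequality, $\Phi^x(\eta')$ is within $O_\prec(\|\Phi^x\|_*^{1/2})$ of its conditional mean. That mean is a polynomial in $\eta_1$ whose norms are no larger, so (a) applies. We get $\mathcal S_{t_0}\eta'-\mathcal S_{t_0}u\prec\delta^{3/2}/t_0$, and Gronwall's inequality finishes the proof. ∎

## 4. Correlation bounds

In Sections 4 and 5 the initial state is deterministic and $\|\mathcal S_1\eta-U\|_\infty\prec\theta$. We use the $v$-function hierarchy, as in [DP]:
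$$\begin{aligned}\partial_tV_A={}&\delta^{-2}SV_A+\delta^{-2}\!\!\sum_{\{a,b\}\subset A,\ a\sim b}\!\!\Big[(m_a-m_b)(V_{A\setminus a}-V_{A\setminus b})-\tfrac12(m_a-m_b)^2V_{A\setminus\{a,b\}}\Big]\\&+\sum_{x\in A}E\Big[(F_x(\eta_t)-EF_x(\eta_t))\prod_{y\in A\setminus x}v_y\Big].\end{aligned}\tag{4.1}$$
Here $V_\emptyset=1$, $V_{\{x\}}=0$, and $|m_a-m_b|\le C\delta$ for $t\ge1$. Also $EF_x(\eta_t)=F_x(m)+Q_x$, where
$$Q_x=\beta\operatorname{avg}_{a\perp b}\big[(1-m_x)V_{x+a,x+b}-m_{x+b}V_{x,x+a}-m_{x+a}V_{x,x+b}-V_{x,x+a,x+b}\big].\tag{4.2}$$

Write $V_k$ for $V$ on sets of size $k$. Expand $F_x$ in the $v$'s and use $v_y^2=(1-2m_y)v_y+\chi(m_y)$. Apart from $\delta^{-2}SV_A$, the right side of (4.1) then has five kinds of terms.

1. *Sources:* bounded multiples of $V_\emptyset$. These occur only when $A$ is an edge or a corner $\{x,x+a,x+b\}$.
2. *Gradient terms:* $O(\delta^{-1})\nabla V_{k-1}$, when $A$ is in contact.
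3. *Contact terms:* $O(1)V_{A'}$ with $|A'|\ge2$, where $A'$ differs from $A$ only next to a contact.
4. *Free terms:* $O(1)V_{A'}$, where one site of $A$ is replaced by one, two or three sites within distance 1 of it.
5. *Removal terms:* $-Q_xV_{A\setminus x}$, with $Q_x\prec\delta^2$.

Define $\lambda(A)=\delta^{-1}\wedge\max_{x\in A}\operatorname{dist}(x,A\setminus x)$, and
$$\varpi_2=\delta^2\lambda^{-1},\qquad\varpi_3=\delta^2\lambda^{-5/2},\qquad\varpi_k=\delta^{11/4}\lambda^{-7/4}\quad(k\ge4).$$
Note that $\delta^{9/2}\le\varpi_k\le\varpi_2$.

**Lemma 5.** *For $2\le t\le3\tau$ and fixed $k\ge2$, $V_k\prec\varpi_k$. Moreover $\nabla^jV_2\prec\delta^2\lambda^{-1-j}$ for $j=1,2$.*

*Proof.* Let $A_s$ be the stirred set, $\lambda=\lambda(A)$, $s\le\delta^{-2}$ and $0\le a\le3$. Then
$$E\lambda(A_s)^{-a}\prec(\lambda+\sqrt s)^{-a},\qquad E[\lambda(A_s)^{-a};\text{contact}]\prec\bar s^{-3/2}(\lambda+\sqrt s)^{-a}\quad(k\ge3).\tag{4.3}$$
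Indeed, if $\lambda$ exceeds the distance travelled, the most isolated particle stays isolated. Otherwise use Lemma 2(i): each independent requirement that two particles be within distance $r$ costs a factor $\prec(r/\sqrt{\bar s})^3$. For $k=2$, splitting the time in half and using Lemma 2(iii) gives
$$\sum_{B\text{ edge}}|\nabla^jP_s(A,B)|\prec(\lambda+\sqrt s)^{-3-j}.\tag{4.4}$$

Let $M_k=\sup|V_k|/\varpi_k$, and include $\sup|\nabla V_2|/(\delta^2\lambda^{-2})$ in $M_2$. Apply Duhamel's formula to (4.1) on an interval of length $t_0$. Let $M$ be the largest $M_j$, $j\le k+2$, on that interval.

*The initial term.* Extend $V$ by zero to tuples with repetitions. By inclusion–exclusion, $P^0_{t_0/\delta^2}V_k$ is a combination of expected products of sums $\sum_x\prod_{i\in B}(\phi_i(x)v_x)$. Here the $\phi_i$ are random walk kernels and $B$ runs over the blocks of a partition. Each sum is $\prec(\delta^{3/2}t_0^{-3/4})^{|B|}$. For $|B|=1$ this is Lemma 4, and otherwise it follows from $\sup\phi_i\le C\delta^3t_0^{-3/2}$. Thus $P^0V_k\prec t_0^{-C}\varpi_k$.

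By Lemma 2(ii), $(P-P^0)V_k$ is $\prec\delta^4/t_0$ for $k=2$ and $\prec M\delta^{19/4}/t_0$ for $k\ge4$. For $k=3$ split according to whether $\lambda(B)\le\delta^{-1/4}$. This gives $\delta^{9/2}t_0^{-3}+M\delta^{37/8}/t_0$. For $k=2$, each difference gains a factor $\delta t_0^{-1/2}$.

*Other terms, $k=2$.* By (4.4), sources and contact terms contribute $\prec\delta^2\lambda^{-1-j}$ to $\nabla^jV_2$. Free terms contribute $\prec M\varpi_2\int_0^{t_0}(1+t/\delta^2)^{-j/2}dt$. For $j\le1$ this is $\prec t_0^{1/2}M\delta^2\lambda^{-1-j}$.

*Other terms, $k\ge3$.* Use (4.3).

- The source contributes $\prec\delta^2\lambda^{-3}$, and only for $k=3$.
- Gradient terms contribute $\prec M\delta^3\lambda^{-2}$ for $k=3$, and $\prec M\delta\varpi_{k-1}$ for $k\ge4$. Both are at most $\delta^{1/4}M\varpi_k$.
- Contact and removal terms contribute $\prec M\delta^4\lambda^{-1}\le\delta^{1/2}M\varpi_k$.
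- Free terms with $|A'|=3$ contribute $\prec t_0M\varpi_3$.
- For free terms with $|A'|\ge4$, bound $\lambda(A')$ below using the minimal distance in $A_s$. They contribute $\prec M\int_0^{t_0}\delta^{11/4}(t/\delta^2)^{-7/8}dt\prec t_0^{1/8}M\varpi_k$.

Altogether $M_k\prec t_0^{-C}+t_0^{1/8}M$, with $C$ absolute. Since $M\le C\delta^{-9/2}$ trivially, a bounded number of iterations gives $M_k\prec1$. The case $j=2$ now follows from the estimates for $k=2$ above. ∎

## 5. The equation for the mean

Let $G$ solve $\sum_{y\sim x}(G(x)-G(y))=1_{x=0}$ and vanish at infinity. Put $G_1=G(\mathbf e_1)$, $G_2=G(\mathbf e_1+\mathbf e_2)$ and $g=G_1-G_2$. Applying $S$ to $G(b-a)$ shows that two stirred particles started at $a,b$ spend expected time $2d\,G(b-a)$ in contact. Let $G_3$ be the expected time that three particles started at a corner spend in corners. Define
$$g_2(u)=\beta\big(2uG_1-(1-u)G_2\big),\qquad g_1(u)=-4\beta\chi^2g_2(u)-\frac{\beta^2G_3(1-u)\chi^2}{2d(d-1)},$$
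$$N(u)=g_1(u)+g_2(u)\Gamma(u),\qquad\mathcal E(u)=Du+F(u)+\delta^2N(u).$$
Note that $g_2(u)=\frac23\beta g+\text{const}\cdot(u-\frac13)$.

With $g_1,g_2$ taken at $\beta=9/2$, define $a_d$ by $\int\mathcal BU'=0$, where
$$\mathcal B=a_dU^2(1-U)+\tfrac9{2d}\chi(U)U''+g_1(U)+g_2(U)U'^2.\tag{5.1}$$
Put $\beta_0=9/2+a_d\delta^2$. From now on $\beta-\beta_0\prec\delta^3$.

For an edge $e$ with midpoint $\bar e$, define
$$H(e)=\int_0^\infty\big[\operatorname{avg}_aP_s(\{0,a\},e)-\operatorname{avg}_{a\perp b}P_s(\{a,b\},e)\big]ds,\qquad\mu=\tfrac12\sum_{e\parallel\mathbf e_1}H(e)(\bar e_1^2-\bar e_2^2).$$
Then $\sum_{e\parallel\mathbf e_i}H(e)=2g$. Convergence of the sum defining $\mu$ is shown below.

Finally let $\bar p_a$ be the heat kernel on $n^\perp$, and put $\psi_{a,y}(x)=\delta^dU'(z_x)\bar p_a(y_x-y)$. Brackets denote sums over $x$. By Poisson summation, such sums of smooth functions equal the corresponding integrals up to negligible errors.

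**Proposition 6.** *Write $\partial_tm=\mathcal E(m)+r$. Then $r\prec\delta^3$ for $4\le t\le3\tau$. For $\tau\le t\le3\tau$ and $1\le a\le\delta^{-3}$,*
$$\langle\psi_{a,y},r\rangle=b(t)-3J(\mu-g/4)\,\sigma(n)\,\delta^4+O_\prec(\delta^{4.1}),$$
*where $b(t)\prec\delta^3$ depends only on $t$, $\delta$ and $d$.*

*Proof.* We must expand $r=Q-\delta^2N(m)$.

**Step 1: kernels.** Let $K_t$ be the two-particle semigroup generated by $\delta^{-2}S+\mathcal V$, where $\mathcal V(a,b)=f'(U(z_a))+f'(U(z_b))$. Let $\bar K_t$ be the analogous kernel for two independent Brownian motions, sampled on the lattice and multiplied by $\delta^{2d}$. Let $\bar P$ be the same without the potential. For $\delta^2\le t\le3\tau$ and $s=t/\delta^2$,
$$\|K_t-\bar K_t\|_{\rm op}\prec s^{-1},\qquad\sup|P_s-\bar P_s|\prec s^{-d-1},\qquad\sup|(K_t-P_s)-(\bar K_t-\bar P_s)|\prec\delta^2s^{-d}.\tag{5.2}$$
Here $\|\cdot\|_{\rm op}$ is the largest absolute row or column sum.

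To prove this, start from $\|P_s-\bar P_s\|_{\rm op}\prec s^{-1}$, which is Lemma 2(ii) together with the local central limit theorem. Compare the formula $K_t=P_s+\int_0^tP_{(t-t')/\delta^2}\mathcal VK_{t'}\,dt'$ with its Brownian counterpart. Replacing the intermediate integral by a sum over distinct sites has relative error $\prec1\wedge\delta^2/\min(t',t-t')$, whose time integral is $\prec\delta^2$. Gronwall's inequality gives the first bound for $t\le1$, and boundedness of $e^{tL}$ extends it to $t\le3\tau$.

Splitting $t$ into halves turns these bounds into the bound $s^{-d-1}$ in sup norm, for both $P-\bar P$ and $K-\bar K$. For the last claim, use the Duhamel formula again. Estimate the longer factor in sup norm and the shorter in operator norm.

In particular, for pairs $A,B$ of bounded diameter with midpoints $\bar A,\bar B$,
$$P_s(A,B)=c_d\,s^{-d}e^{-|\bar A-\bar B|^2/s}+O_\prec(s^{-d-1}).\tag{5.3}$$
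So the integrand defining $H$ has total mass $O(\bar s^{-5/2+\epsilon})$, spread over distances of order $\sqrt s$. Hence $\mu$ is finite.

**Step 2: Duhamel formulas.** By Lemma 4 and (3.2), both $m-U$ and $(\partial_t-D)(m-U)$ are $\prec\theta$ for $t\ge1$. Heat kernel estimates give, for $t\ge2$,
$$\delta^{-j}\nabla^j(m-U)\prec\theta\quad(j\le2),\qquad\partial_tm\prec\theta.\tag{5.4}$$
By interpolation, $m-U$ and $\delta^{-1}\nabla(m-U)$ have increments $\prec\theta(\delta|x-x'|+|t-t'|^{1/2})$.

For $t\ge3$, (4.1) and Lemma 5 give
$$V_2(t)=K_{t-2}V_2(2)+\int_0^{t-2}K_{t'}(R_2+R_2')(t-t')\,dt',$$
$$V_3(t)=\int_0^1P_{t'/\delta^2}(R_3+R_\nabla+R_3')(t-t')\,dt'+O_\prec(\delta^{9/2}).$$
The source on an edge $\{a,b\}$ is $R_2=R^{\rm s}+R^{\rm b}$, where
$$R^{\rm s}=-\tfrac12\delta^{-2}(m_a-m_b)^2,\qquad R^{\rm b}=\chi(m_b)\partial_bF_a(m)+\chi(m_a)\partial_aF_b(m).$$
The source on a corner is $R_3=\beta(1-m_x)\chi(m_{x+a})\chi(m_{x+b})/(2d(d-1))$. The gradient term is $R_\nabla$, and $R'_2,R_3'$ collect all other terms.

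The linear free terms for $V_2$ differ from $\mathcal VV_2$ by $O(|\nabla^2V_2|+\delta|\nabla V_2|)+O_\prec(\theta|V_2|)$, because the birth rule is symmetric. So $R_2'\prec\delta^2\lambda^{-12/5}$. Together with the estimates in the proof of Lemma 5, this gives, for $s\le\delta^{-2}$,
$$P_sR_2',\ P_sR_3'\prec\delta^2\bar s^{-6/5},\qquad P_sR_\nabla\prec\delta\,\bar s^{-5/2}.\tag{5.5}$$

**Step 3: leading order.** Let $A$ have two or three sites, all within distance $\ell\ge1$ of $x$. The initial term, the part $(K-P)R_2$, and the terms in (5.5) each contribute $\prec\delta^3$. In $\int P_sR_k\,ds$, freeze $m$ and $\delta^{-1}\nabla m$ at $(x,t)$ and extend the integral to infinity. This costs $\prec\delta^3+\delta^2\int\bar s^{-3/2}\delta(\ell+\sqrt s)\,ds\prec\delta^3\ell$. So
$$V_A=\delta^2\,\Upsilon_{A-x}(m_x,\delta^{-1}\nabla m_x)+O_\prec(\delta^3\ell),\tag{5.6}$$
where $\Upsilon$ is a polynomial with bounded coefficients, at most quadratic in the gradient.

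The frozen edge source, averaged over directions, is $(4\beta\chi^2-\Gamma)/(2d)$ up to $O(\delta)$. Since (4.2) has cubic symmetry, $Q=\delta^2N(m)+O_\prec(\delta^3)$. This proves $r\prec\delta^3$.

Apply the same freezing to the difference between the sources at $m$ and at $U$. By (5.4), every error gains a factor $\theta$. Hence, up to $O_\prec(\theta\delta^3)$, we may compute $r$ with $m$ replaced by $U$ in $N$, in the sources and in the coefficients of (4.2). We may also replace $\beta$ by $\beta_0$ and $h$ by $0$ there.

**Step 4: the next orders.** Call a term *low* if it equals $\sum_{|\alpha|\le3}a_\alpha(z_x,t)n^\alpha$, where the $a_\alpha$ do not depend on $n,\zeta,\eta$ and have all $z$-derivatives $\prec1$. Call a term *odd* if it is a smooth function of $(y_x,z_x)$ that is odd in $z$. Odd terms pair negligibly with $\psi_{a,y}$. In a Taylor expansion about $z_x$, each order raises the degree in $n$ by one. We go through the contributions to (4.2).

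*(i) The initial term.* We have $K_1V_2(2)\prec\delta^3$. By (5.2) and the spectral gap, for $t\ge\tau$ the term equals
$$\Xi(y_a,y_b)U'(z_a)U'(z_b)+O_\prec(\delta^5),$$
where $\Xi$ and its derivatives are $\prec\delta^3$. First-order offsets cancel in (4.2) by symmetry. What remains is $\frac12f''(U)U'^2\,\Xi(y_x,y_x)+O_\prec(\delta^5)$, and the main term is odd.

*(ii) The terms $R_2'$ and $R_3'$.* By (5.5), times $s>\delta^{-1/2}$ contribute $\prec\delta^{4.1}$. For smaller $s$, all relevant sites are within $O_\prec(\delta^{-1/4})$ of $x$. Replace $K$ by $P$, freeze the coefficients, discard $V_k$ for $k\ge4$, and use (5.6). The integrand changes by $O_\prec(\delta^{11/4})$, so the integral changes by $O_\prec(\delta^{17/4})$. The result is low.

*(iii) The source $R_3$.* The probability of being in a corner is $\prec\bar s^{-3}$. Taylor expansion to second order gives a low term. The remainder is $\prec\delta^2\int\bar s^{-3}(\delta\sqrt{\bar s})^3ds\prec\delta^5$.

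*(iv) The gradient term.* By (5.5), times $s>\delta^{-3/4}$ contribute $\prec\delta^{33/8}$. Put $C^{\rm s}=\int_0^1P_{t'/\delta^2}R^{\rm s}dt'$, with the source evaluated at $U$. Write Duhamel's formula for $V_2$ with $P$ over a unit time, and expand $R^{\rm b}$ to first order. By (4.4) and Lemma 2(iii), within distance $\ell$ of $x$,
$$\nabla V_2=\nabla C^{\rm s}+(\text{a polynomial of degree}\le1\text{ in }n)+O_\prec(\delta^2\theta+\delta^4\ell^2).$$
The error contributes $\prec\delta\int_0^{\delta^{-3/4}}\bar s^{-3/2}(\delta^2\theta+\delta^4\bar s)\,ds\prec\delta^{4.4}$.

In the polynomial part, expand the factor $(m_a-m_b)/\delta$ up to degree 2 in $n$, with remainder $\prec\theta+\delta^2\bar s$. This gives a low term and an error $\prec\delta^{4.4}$.

In the part with $C^{\rm s}$, replace $m$ by $U$ at the same cost. This part is then a homogeneous cubic functional of $U-\frac13$, invariant under lattice inversion about $x$. Since $U-\frac13$ is odd, it is exactly odd.

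*(v) The term $(K-P)R_2$.* For $t'\le\delta^{4/3}$, the Feynman–Kac formula gives
$$K_{t'}-P_s=\big[2t'f'(U(z_x))+O_\prec(t'(\delta+\sqrt{t'}))\big]P_s .$$
Freezing the source gives a low term, with error $\prec\delta^{13/3}$.

For $t'>\delta^{4/3}$, replace $K-P$ by $\bar K-\bar P$, and move both sites of each pair to their midpoint. The kernel on unordered pairs is even in these offsets. By (5.2), the total error is $\prec\delta^2\int_{\delta^{4/3}}s^{-3/2}dt'\prec\delta^{13/3}$.

Summed over edge directions, the source at the midpoint is $2\beta\chi(U)^2-\frac12U'^2+O(\delta^2)$. By rotation invariance of Brownian motion, the result is a smooth function of $z_{\bar A}$ that is independent of $n$ and of size $\prec\delta^3$. Expanding the offsets in (4.2) to first order gives a low term plus $O_\prec(\delta^5)$.

*(vi) The term $PR^{\rm b}$.* Expand the source about the midpoint of its edge to second order. Times $s\le1$ are handled by Taylor expansion. For $s\ge1$, use (5.3) to split the sum over edges into a Gaussian integral and a correction.

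For each Taylor coefficient of the source, the Gaussian integral depends only on $z_{\bar A}$. In the correction, expand the source about $z_x$ to second order. The remainder contributes $\prec\delta^2\int s^{-5/2}(\delta\sqrt s)^3ds\prec\delta^5$, and so does its Riemann-sum error. Terms of degree $j$ in $n$ are $\prec\delta^{2+j}$. So the whole contribution is low up to $O_\prec(\delta^5)$.

*(vii) The term $PR^{\rm s}$, together with $-\delta^2N(U)$.* The term $\delta^2g_1(U)$ is low. In the coefficients of (4.2) and in $g_2$, write $U=\frac13+(U-\frac13)$. The parts containing $U-\frac13$ are odd. Writing $\nabla_eU$ for the difference of $U$ across $e$, what is left is
$$\tfrac23\beta\Big[\tfrac12\sum_eH(e)(\nabla_{x+e}U)^2-\delta^2g\,\Gamma(U)\Big],$$
with the integral defining $H$ cut off at $s=(t-2)/\delta^2$.

The second term in the bracket has the same form as the first, with $H$ replaced by $g$ on the $2d$ edges at the origin. That kernel has the same mass as $H$ in each direction, and its value of $\mu$ is $g/4$. Expand about $z_x$. Odd moments vanish. By the bound after (5.3), the cutoff and the fourth moments cost $O_\prec(\delta^5)$. So the bracket equals
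$$\delta^4\big[\tfrac12(\mu-g/4)\sigma(n)+\text{const}\big](U'^2)''+O_\prec(\delta^5).$$
Now use $\int U'(U'^2)''=-2J$ and $\frac23\beta=3+O(\delta^2)$.

**Step 5: symmetry.** We have proved the claimed formula with $b(t)$ replaced by a polynomial in $n$ of degree at most 3. The left side is unchanged when a symmetry of the cube is applied to $\eta$, $n$ and $y$ together. So we may average this polynomial over the cubic group. An invariant polynomial of degree at most 3 is constant on the sphere. ∎

## 6. The anisotropy does not vanish

### The corrected profile

On functions of $z$,
$$Du=\tfrac12u''+\tfrac{\delta^2\sigma}{24}u''''+O(\delta^4),$$
$$\operatorname{avg}_{a\perp b}u_{x+a}u_{x+b}=u^2+\tfrac{2\delta^2}{d}uDu+\frac{\delta^4(1-\sigma)}{4d(d-1)}u''^2+O(\delta^6).$$
Both $\mathcal B$ and $U''''$ are orthogonal to $U'$. So we can solve $LU_1=-\mathcal B$ with $U_1$ bounded, and $LU_2=-U''''/24$ with $U_2$ odd and decaying. Put
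$$W=U+\delta^2(U_1+\sigma U_2).$$
At $\beta=\beta_0$ we have $\mathcal E(W)=O(\delta^4)$ and $DW=-f(W)-\delta^2\mathcal B+O(\delta^4)$. The limits $W(\pm\infty)$ do not depend on $n$.

We find how $\int W'\mathcal E(W)$ depends on $n$, up to $O(\delta^5)$.

- Since $D$ is a symmetric convolution, $\int W'DW=0$ and $\int W'\Gamma(W)=-4\int WW'DW$.
- For any polynomial $a$, $\int W'a(W)$ depends only on the limits of $W$.
- By the formula for $DW$, $\delta^2\int W'a(W)DW$ is independent of $n$ to this order.
- In $\delta^2\int W'(W-\frac13)\Gamma(W)$, the coefficient of $\sigma\delta^4$ is the integral of an odd function.

Only the term with $(1-\sigma)u''^2$ remains. We may replace $W'$ by $U'$ at cost $O(\delta^6)$. Restoring the dependence on $\beta$ gives
$$\int U'\mathcal E(W)=\tfrac4{81}(\beta-\beta_0)+b_0-\frac{3J\sigma\delta^4}{4d(d-1)}+O_\prec(\delta^5),\tag{6.1}$$
where $b_0=O(\delta^4)$ does not depend on $n$.

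### The constant $\mu$

Let $\nu$ be the signed measure on starting pairs in the definition of $H$, symmetrized on ordered pairs. Put $\Psi=\int_0^\infty\nu P_s\,ds$. For $k\in\mathbb R$ define
$$\Psi_k(r)=\sum_{b-a=r}\Psi(a,b)e^{ik(a_1+b_1)/2},\qquad\Psi_k(0)=0,$$
$$X_i=\Psi_k(\mathbf e_i)=\tfrac12\sum_{e\parallel\mathbf e_i}H(e)\cos(k\bar e_1).$$
Use the parameter $\xi=1-\cos(k/2)$. At $\xi=0$ we have $X_i=g$ and $\partial_\xi(X_1-X_2)=-4\mu$.

Let $\tilde\Omega,\tilde\Omega_2$ be $\Omega,\Omega_2$ with $\omega_1$ replaced by $\omega_1+\xi\cos p_1$. In the variable $r$, the operator $-S^0$ has symbol $2\tilde\Omega$. The equation $-S\Psi=\nu$ says that $-S^0\Psi_k$ equals the transform of $\nu$, plus $X_j$ at $\pm\mathbf e_j$, plus $2\xi X_1-2\sum_jX_j$ at $0$.

With primes referring to the second particle, the Fourier transform of $\nu$ is
$$\frac{\Omega+\Omega'}{2d}-\frac{\sum_{i\ne j}\omega_i\omega_j'}{d(d-1)}.$$
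Evaluate it at the momenta $k\mathbf e_1/2\mp p$. Up to terms odd in $p_1$, we get
$$\hat\Psi_k(p)=\frac1{2d}-\frac{\tilde\Omega-\tilde\Omega_2/\tilde\Omega}{2d(d-1)}+\frac{\xi X_1-\sum_jX_j\omega_j}{\tilde\Omega}.$$
At $\xi=0$, the condition $E\hat\Psi_k=0$ gives $g=q/(2d)>0$.

Next differentiate $X_1-X_2=-E[(\omega_1-\omega_2)\hat\Psi_k]$ at $\xi=0$. Symmetrizing in the indices 1 and 2 shows that
$$E\big[(\omega_1-\omega_2)\cos p_1\,(1-2\omega_1/\Omega+\Omega_2/\Omega^2)\big]=-I .$$
So $-4\mu=-\frac{I}{2d(d-1)}+gq-4\mu q$, which rearranges to
$$\frac1{4d(d-1)}+\mu-\frac g4=\frac{\Lambda}{4d(d-1)}.\tag{6.2}$$

### Signs

Let $u=(\omega_1+\omega_2)/\Omega\in[0,1]$. Then $\Omega_2/\Omega^2\ge u^2/2$ and $2/\Omega\ge u/2$. So the inner factor in $I$ is at least $(1-u)(2-u)/2\ge0$, and $I\ge0$. Since $\Omega_2<2\Omega$ almost surely,
$$q=\frac{E[d\Omega_2/\Omega-\Omega]}{d(d-1)}<\frac1{d-1}\le\frac2{d+1}.$$
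Thus $(d-1)q<2(1-q)$, and **$\Lambda>0$**.

From (5.1),
$$\tfrac4{81}a_d=-\int_0^{2/3}g_1(u)\,du+\Big(\frac3{4d}-3g\Big)\frac8{405}.$$
Dropping the $G_3$ term gives $-\int_0^{2/3}g_1\ge(248G_1-164G_2)/135>g$. Hence **$a_d>0$**.

Finally, let $\bar b$ be the average of $b(t)$ over $[\tau+1,2\tau+1]$. Define
$$\beta_\delta=\beta_0-\tfrac{81}4(b_0+\bar b),\qquad c(n)=\frac{4}{81\|U'\|_2^2}\big(\beta-\beta_\delta-\kappa\sigma(n)\delta^4\big).$$
Then $\beta_\delta-\beta_0\prec\delta^3$. By (6.1), (6.2) and Proposition 6, the average of $\langle\psi_{a,y},\mathcal E(W)+r\rangle$ over that time interval is
$$\|U'\|_2^2\,c(n)+O_\prec(\delta^{4.1}).\tag{6.3}$$

## 7. The front moves at speed $c(n)$

From now on $\beta=\beta_\delta+O(\delta^4)$. Let $T$ be the multiple of $\tau$ nearest to $\delta^{-2.56}$. Then $\theta_0\ll\delta^4T\ll\theta$.

**Proposition 7.** *If $\|\mathcal S_1\eta-U\|_\infty\prec\theta_0$, then*
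$$\mathcal S_1\eta_T=U+\big(c(n)T+O_\prec(\theta_0)\big)U'+O_\prec(\delta^{3/2}).$$

*Proof.* **One period.** First assume only $\|\mathcal S_1\eta-U\|_\infty\le\theta$. Put $w=m-W$, and let $\mathcal L$ be the linearization of $\mathcal E$ at $W$. By (5.4), for $4\le t\le3\tau$,
$$\partial_tw=\mathcal E(W)+r+\mathcal Lw+\tfrac12f''(U)w^2+O_\prec(\theta^3).\tag{7.1}$$
In particular $\partial_tw=(D+f'(U))w+O_\prec(\theta^2)$. Use the one-particle version of (5.2), which has the same proof, and the spectral gap. For $4\le t'\le t-\tau/2$ we obtain
$$w_t(x)=\|U'\|_2^{-2}\,U'(z_x)\,\langle\psi_{t-t',y_x},w_{t'}\rangle+O_\prec(\theta^2).\tag{7.2}$$
So for $t\ge\tau$ the quadratic term in (7.1) is odd up to $O_\prec(\theta^3)$, and $\theta^3=\delta^{4.2}$.

On smooth functions of $z$, write $\mathcal L=L+\delta^2L_1+O_\prec(\delta^3)$. Differentiating $\mathcal E(W)=O_\prec(\delta^3)$ in $z$ shows that $\int U'L_1U'=0$. Hence $L\phi_1=-L_1^*U'$ has an exponentially decaying solution. Define
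$$\tilde\psi_a(x)=\delta^d(U'+\delta^2\phi_1)(z_x)\,\bar p_a(y_x-y).$$
The function $(\mathcal L^*-\partial_a)\tilde\psi_a$ has $\ell^1$ norm $\prec\delta^3+\delta^2a^{-1/2}$, because every remaining term of order $\delta^2$ contains a derivative of $\bar p_a$.

Let $a\ge\tau$ decrease at unit speed. By (6.3) and (7.1), the increment of $\langle\tilde\psi_a,w\rangle$ over $[\tau+1,2\tau+1]$ is
$$\|U'\|_2^2\,c(n)\tau+O_\prec\big(\delta^{4.1}+\theta\delta^2a^{-1/2}\big).\tag{7.3}$$

**Joining the periods.** Let $\mathcal F_t$ be the filtration of the process, and put $T_j=j\tau+1$. Stop at the first $j$ with $\|\mathcal S_1\eta_{j\tau}-U\|_\infty>\theta$. By Lemma 4, w.o.p. this is not $0$ or $1$. Define
$$w_t=E[\eta_t\mid\mathcal F_{j\tau}]-W\qquad\text{for }T_{j+1}\le t<T_{j+2}.$$
Before stopping, (7.2) and (7.3) apply on each of these intervals. At time $T_{j+1}$ the field jumps by
$$Z_j=E[\eta_{T_{j+1}}\mid\mathcal F_{j\tau}]-E[\eta_{T_{j+1}}\mid\mathcal F_{(j-1)\tau}].$$

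By Lemma 4 and (3.2), $Z_j\prec\delta^{3/2}$. Given $\mathcal F_{(j-1)\tau}$, the field $Z_j$ is centred. By locality, it has range of dependence $\prec\delta^{-1}$ up to negligible errors. The weight $\tilde\psi_a$ has bounded total mass, and mass $O(a^{-(d-1)/2})$ in each cube of side $\delta^{-1}$. Since $d\ge3$, Hoeffding's inequality gives $\langle\tilde\psi_a,Z_j\rangle\prec\delta^{3/2}a^{-1/2}$.

Take $a=\tau+T_k-t$. The sum of $1/a$ over the periods is at most logarithmic. By Azuma's inequality, the jumps contribute $O_\prec(\delta^{3/2})$ in total. The errors in (7.3) add up to $\prec\delta^{4.1}T+\theta\delta^2\sqrt T\prec\delta^{3/2}$. Also $w_{T_1}\prec\theta_0$. Therefore
$$\langle\psi_{\tau,y},w_{T_k}\rangle=\|U'\|_2^2\,c(n)k\tau+O_\prec(\theta_0).$$
Apply (7.2) on $[T_k,T_{k+1})$, and then Lemma 4. This gives
$$\mathcal S_1\eta_{(k+1)\tau}=U+\big(c(n)k\tau+O_\prec(\theta_0)\big)U'+O_\prec(\delta^{3/2}).$$
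The right side is within $O(\delta^{1.44})\ll\theta$ of $U$. So w.o.p. we do not stop before time $T$, and the proposition follows. ∎

Let $\Pi\eta(x)$ be $\mathcal S_1\eta(x)$ computed after emptying all sites farther than $\delta^{-2}$ from $x$. It is local and increasing in $\eta$, and it differs negligibly from $\mathcal S_1\eta(x)$. Put $T'=T+1$.

**Corollary 8.** *If $\Pi\eta\le U+3\theta_0$ within distance $\delta^{-5}$ of $x$, then w.o.p.*
$$\Pi\eta_{T'}(x)\le U\big(z_x+(c(n)+\delta^{4.02})T'\big)+\theta_0 .$$
*If $\Pi\eta\ge U-3\theta_0$ there, then w.o.p. $\Pi\eta_{T'}(x)\ge U(z_x+(c(n)-\delta^{4.02})T')-\theta_0$.*

*Proof.* By locality we may empty all sites beyond distance $\delta^{-5}/2$. The hypothesis then holds everywhere. Apply Lemma 4(c) with $u=\max(\mathcal S_1\eta,U)$. The resulting $\eta'\ge\eta_1$ satisfies the hypothesis of Proposition 7. The claim follows by attractiveness, since $\delta^{4.02}T\approx\delta^{1.46}\gg\theta_0$. The lower bound is proved in the same way. ∎

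## 8. Proof of Theorem 1

Fix $b\in\mathbb R$ and let $\beta=\beta_\delta+b\delta^4$. Then $\tilde c(n)=\delta^{-4}c(n)$ is a positive multiple of $b-\kappa\sigma(n)$. It is even in $n$ and does not depend on $\delta$. The function $\sigma$ ranges from $1/d$ on the diagonals to $1$ on the axes.

Call a set *dense* if $\Pi\eta\ge2/3-2\theta_0$ on it, and *sparse* if $\Pi\eta\le2\theta_0$ on it. Let $\ell\approx\delta^{-20}$, and let $T_*$ be the multiple of $T'$ nearest to $\ell\delta^{-3}$.

**Lemma 9.** *Fix $v\in\mathbb R^d$, $\gamma\in\mathbb R$ and $R>|\gamma|$. Suppose $v\cdot n+\gamma<\tilde c(n)$ for all unit $n$. If the ball $B(0,R\ell)$ is dense, then w.o.p. $B(v\ell,(R+\gamma)\ell)$ is dense at time $T_*$. The same holds for sparse balls with $-\tilde c$ in place of $\tilde c$. Both statements remain true if the sites outside $B(0,C\ell)$ are frozen in any state, for a suitable constant $C$.*

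*Proof.* Let a centre $x_t$ move with velocity $v\delta^3$. Let a radius $R_t$ start at $R\ell-\delta^{-6}$ and grow at rate $\gamma'\delta^3$, with $\gamma'$ slightly larger than $\gamma$. We claim that at multiples of $T'$,
$$\Pi\eta_t(x)\ge U\big(\delta(R_t-|x-x_t|)\big)-2\theta_0 .$$
This holds at time 0. On any ball of radius $\delta^{-5}$, the profile on the right differs from a flat front by $O(\delta^{10})$. So Corollary 8 carries the inequality from one step to the next, and a union bound finishes the proof.

For sparse balls use the upper bound $U(\delta(|x-x_t|-R_t))+2\theta_0$, from time $T'$ on. At time $T'$ it holds inside the ball by Corollary 8 with a distant front. Far outside the ball, Lemma 4(b) supplies it at every step. All steps are local, which gives the last assertion. ∎

**A block rule.** Suppose $\tilde c(n_*)>0$. For large $M$, Lemma 9 applies with $v=-Mn_*$ and $\gamma=\tilde c(n_*)/2-M$. The final ball then protrudes beyond the initial ball in direction $-n_*$ by $\tilde c(n_*)\ell/2$.

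Tile $\mathbb Z^d$ by cubes, called blocks, whose side is a small fixed multiple of $\ell$. We obtain a finite set $\mathcal Z_{n_*}\subset\{j\in\mathbb Z^d:j\cdot n_*\ge1\}$, independent of $\delta$, with this property:

> (R) If all blocks in $i+\mathcal Z_{n_*}$ are dense, then w.o.p. block $i$ is dense a time $T_*$ later.

Since $\tilde c$ is even, (R) also holds for $-n_*$. If $\tilde c(n_*)<0$, the same holds with "sparse" in place of "dense".

**Stability of the two phases.** We use Toom's theorem [T] in the following form; see also [SST]. Consider the rule that makes $i$ good if $i+\mathcal Z$ or $i+\mathcal Z'$ was entirely good at the previous step, where $\mathcal Z,\mathcal Z'$ are finite sets with disjoint convex hulls. Start with all sites good. Suppose that for every $k$, the probability of errors at any $k$ given space-time points is at most $\epsilon^k$. Then the probability that a given point is not good tends to $0$ with $\epsilon$, uniformly in time.

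Take $\mathcal Z_{\pm n_*}$ as the two sets. Declare an error if the hypothesis of (R) holds but its conclusion fails for the process frozen in the unfavourable state outside a bounded number of blocks. By attractiveness, this process bounds the true one. Given the past, errors are finitely dependent and have negligible probability. So Toom's theorem applies.

If $b>\kappa/d$, take $n_*$ diagonal and start from all sites occupied. This gives $\rho^+\ge2/3-o(1)$, and Lemma 4(b) gives the reverse bound. If $b<\kappa$, take $n_*=\mathbf e_1$ and start from the empty state. Thus
$$b>\kappa/d\ \Rightarrow\ \rho^+\to2/3,\qquad\qquad b<\kappa\ \Rightarrow\ \rho^-\to0.\tag{8.1}$$

For the rest of the proof, $h=0$.

**Survival for $b>\kappa$.** Now $\tilde c>0$ everywhere, so Lemma 9 applies with $v=0$ and some $\gamma>0$. W.o.p. a dense ball produces dense translates of itself in the directions $\pm\mathbf e_1$. Comparison with finitely dependent oriented percolation, as in [DN], shows that a large finite population survives with positive probability.

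**Sparse regions become empty.** Suppose $B(x,\delta^{-3})$ is sparse. We claim that $\eta_\tau(x)=0$ w.o.p.

By locality we may empty all sites outside $B(x,\delta^{-3}/2)$. Lemma 4 with a distant front gives $\mathcal S_1\eta_t\prec\theta_0$ for $1\le t\le\tau$. Since $\mathcal S_1\eta\ge e^{-1}e^D\eta$, each cube of side $\delta^{-1}$ then holds $\prec\theta_0\delta^{-d}$ particles.

Start from such a configuration, with $\mathsf N$ particles in all. Apply (3.1) twice to the particle number, over the time $t_1=\delta^{1/d}$.

- Deaths contribute $-t_1\mathsf N$.
- The second-order term is $O(t_1^2\mathsf N)$, and so is the contribution of births before time $t_1^2$.
- A later birth requires two particles to be stirred to within distance 2. By Lemma 2(i), the rate of such births is $\prec\mathsf N\theta_0t_1^{-d}=\delta^{0.48}\mathsf N$.

So the expected number of particles contracts by a factor $1-t_1/2$ per step, as long as the density bound holds. The claim follows.

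Consequently, when $\tilde c(n_*)<0$, rule (R) holds for *empty* blocks, with time step $T_*+\tau$.

**Extinction.** Call a block *bad* if it is not empty. Call a bad block an *error* if some applicable instance of (R) says it should be empty. Put $\alpha=\delta^5$. An error has negligible conditional probability. By locality, this probability is also at most $e^{-\Delta}$ if the nearest bad block at the previous step is at distance $\Delta\ge\delta^{-5}$. So for every $N$ and small $\delta$,
$$P(i\text{ is an error}\mid\text{past})\le\delta^N\sum_{j\text{ bad}}e^{-2\alpha|i-j|}.\tag{8.2}$$

*Finite populations die if $b<\kappa$.* Give block $i$ the weight $e^{\alpha i_1}$. Let $B_k$ and $E_k$ be the expected total weights of the bad blocks and of the errors at step $k$, with $E_0=B_0$.

A bad block that is not an error has a bad parent at the previous step. This parent lies within bounded distance and has weight larger by a factor of at least $e^{\alpha/2}$. Trace parents back to an error or to time 0. With (8.2), this gives, for every $N$,
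$$B_k\le C\sum_{l\le k}(1+k-l)^de^{-\alpha(k-l)/2}E_l,\qquad E_l\le\delta^NB_{l-1}\quad(l\ge1).$$
By induction,
$$B_k\le\delta^{-C}e^{-\alpha k/4}B_0.\tag{8.3}$$
The same holds for the weight $e^{-\alpha i_1}$. Adding the two bounds, the expected number of bad blocks tends to 0.

*$\rho^+=0$ if $b<\kappa/d$.* Now (R) holds for every direction, with uniform constants. Use the weight $e^{-\alpha|i|}$, and at block $i$ use the direction $-i/|i|$. Outside a fixed core $\{|i|\le C\}$, a parent is closer to the origin by at least $1/2$.

So (8.3) holds if $B_k$ counts the bad blocks outside the core, on the event that the core was empty before step $k$. The probability that the core first becomes bad at step $k$ is at most $CB_{k-1}$. If a large enough ball is initially empty, these probabilities sum to less than $1/2$. If the core never becomes bad, then by (8.3) every block is eventually empty at all block times.

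Starting from all sites occupied, such a ball is empty at time 1 with positive probability. So the event that every block is eventually empty has positive probability. It is invariant under translations by blocks, so by ergodicity of the graphical construction it has probability one. Hence $\rho^+=0$.

**Conclusion.** By monotonicity in $\beta$, these results and (8.1) give
$$\beta_e=\beta_\delta+(\kappa/d+o(1))\delta^4,\qquad\beta_f=\beta_\delta+(\kappa+o(1))\delta^4 .$$
Since $\kappa(1-1/d)=3\Lambda/(35d^2)$, this proves (a). Parts (b) and (c) follow from (8.1) and monotonicity. Part (d) follows from $\beta_\delta=9/2+a_d\delta^2+O_\prec(\delta^3)$. ∎
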